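\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Reversible Reeb flows without symmetric orbits]{Equivariant symplectic homology and reversible Reeb flows without symmetric orbits}
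\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a time-reversing symmetry without fixed points forces infinitely many periodic Reeb orbits on the boundary of a starshaped domain in $\R^{2n}$, and on a larger class of Liouville domains. No non-degeneracy, convexity or index condition is imposed. This answers the analogue of the closed geodesic problem for such hypersurfaces in all dimensions. The proof follows the trace of the symmetry on $\Z_p$-equivariant symplectic homology, for a large prime $p$, along an interval of periods on which the Leray--Serre spectral sequence degenerates. As an application, potential wells with a suitable rotational symmetry carry infinitely many periodic orbits on every compact regular energy level surrounding the centre.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{A question on reversible systems.}
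Let $U:\R^n\to\R$ be a smooth potential which is invariant under an orthogonal map $\tau$. The Hamiltonian
\begin{equation}\label{eq:mech}
E(q,p)=\tfrac12|p|^2+U(q)
\end{equation}
is then invariant under the linear map
\begin{equation}\label{eq:g}
g(q,p)=(\tau q,-\tau p),
\end{equation}
which satisfies $g^*\omega=-\omega$ for $\omega=\sum_j dq_j\wedge dp_j$. Such a map sends periodic orbits to periodic orbits and reverses their direction. For $\tau=\id$ the orbits sent to themselves are the brake orbits. At the other extreme, if neither $1$ nor $-1$ is an eigenvalue of $\tau$, then $g$ fixes only the origin, and no non-constant periodic orbit is sent to itself.

The second situation is familiar from Riemannian geometry, where $v\mapsto-v$ reverses the geodesic flow and has no fixed point on the unit tangent bundle. This symmetry is absent from Katok's Finsler spheres \cite{Kat}, which have finitely many closed geodesics. The closed geodesic problem thus has the following counterpart for hypersurfaces in $\R^{2n}$:
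\begin{quote}
\centering
\emph{Does a reversing symmetry without fixed points force infinitely many periodic orbits?}
\end{quote}
The condition on fixed points cannot be dropped. An ellipsoid $\sum_j\pi|z_j|^2/a_j=1$ with pairwise irrational ratios $a_i/a_j$ is invariant under complex conjugation and has only $n$ periodic orbits.

The closest earlier results are the following.
\begin{itemize}
\item (Rabinowitz \cite{Rab}, Viterbo \cite{Vit1}) Starshaped hypersurfaces, and more generally compact hypersurfaces of contact type in $\R^{2n}$, carry a periodic orbit.
\item (Bangert \cite{Ban}, Franks \cite{Fra}) Every Riemannian two-sphere has infinitely many closed geodesics. Its geodesic flow lifts to a starshaped hypersurface in $\C^2$, see \cite{HP}, and $v\mapsto -v$ lifts to a reversing symmetry of order four. This is a special case of the question for $n=2$.
\item (Cristofaro-Gardiner--Hryniewicz--Hutchings--Liu \cite{CHHL1,CHHL2}) A Reeb flow on $S^3$ has two or infinitely many simple periodic orbits, and in the first case their periods are different. This answers the question for starshaped hypersurfaces in $\R^4$.
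\item (\c{C}ineli--Ginzburg--G\"urel \cite{CGG1}) If a dynamically convex starshaped hypersurface in $\R^{2n}$ has finitely many simple periodic orbits, then the homologically visible orbits have distinct periods. This answers the question under dynamical convexity.
\item (\c{C}ineli--Ginzburg--G\"urel \cite{CGG2}) A non-degenerate starshaped hypersurface with an orbit of negative mean index has infinitely many simple periodic orbits.
\item (OpenAI \cite{OAI}) Every Riemannian sphere of dimension at least two has infinitely many closed geodesics.
\end{itemize}
We know of no earlier answer for hypersurfaces in $\R^{2n}$, $n\geq3$, without an assumption on the indices of the orbits. In these dimensions it is not even known whether every starshaped hypersurface has two periodic orbits, see \cite{CGG1}.

\subsection*{The question in contact geometry.}
Let $W\subset\R^{2n}$ be a compact connected domain with smooth boundary. It is of \emph{restricted contact type} if $\omega$ has a primitive on $\R^{2n}$ whose Liouville vector field points outwards along $\p W$. Starshaped domains are examples. Up to parametrization, the periodic Reeb orbits on $\p W$ are the periodic orbits of any Hamiltonian having $\p W$ as a regular level. Our first result answers the question affirmatively.

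\begin{theorem}\label{thm:linear}
Let $g$ be a linear map of $\R^{2n}$ with $g^*\omega=-\omega$ which fixes no non-zero vector. Let $W$ be a $g$-invariant domain of restricted contact type containing the origin in its interior. Then $\p W$ carries infinitely many geometrically distinct periodic Reeb orbits.
\end{theorem}

For instance, the theorem applies to every smooth starshaped hypersurface in $\mathbb H^m=\R^{4m}$ which is invariant under multiplication by the quaternion $j$. In the mechanical setting it has the following consequence.

\begin{corollary}\label{cor:mech}
Let $U$ be invariant under $\tau\in O(n)$, where neither $1$ nor $-1$ is an eigenvalue of $\tau$. Let $c>U(0)$ be a regular value of $U$ for which $\{U\leq c\}$ is compact. Then the Hamiltonian \eqref{eq:mech} has infinitely many geometrically distinct periodic orbits on $E^{-1}(c)$.
\end{corollary}

Nothing is assumed about the topology of the potential well.

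\begin{example}
Consider a ring of $N\geq3$ particles with potential $U(q)=\sum_{i\in\Z_N}V(q_{i+1}-q_i)$ on the hyperplane $\sum_iq_i=0$, where $V$ is smooth and $V(x)\to\infty$ as $|x|\to\infty$. If $N$ is odd, then the cyclic shift has no eigenvalue $\pm1$ on this hyperplane. Hence there are infinitely many periodic orbits on each regular energy level $c>NV(0)$. This covers the periodic Fermi--Pasta--Ulam chains with an odd number of particles and a confining interaction.
\end{example}

A \emph{real contact manifold} is a triple $(Y,\alpha,\rho)$ consisting of a closed manifold, a contact form and an involution with $\rho^*\alpha=-\alpha$. Kim, Kim and Kwon \cite{KKK} count symmetric periodic orbits when $\rho$ has fixed points. Our second result concerns the complementary case. Here the symmetry need not be linear, and it need not extend to a filling.

\begin{theorem}\label{thm:real}
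Let $(Y,\alpha,\rho)$ be a real contact manifold whose universal cover is contactomorphic to the standard contact sphere $S^{2n-1}$, $n\geq2$. If $\rho$ has no fixed point, then $\alpha$ has infinitely many geometrically distinct periodic Reeb orbits.
\end{theorem}

Theorem~\ref{thm:linear} is deduced from Theorem~\ref{thm:main}, which applies to Liouville domains with vanishing symplectic homology and to reversing symmetries with non-zero Lefschetz number. The proofs have two ingredients, which we now describe.

\subsection*{Equivariant symplectic homology.}
A related construction appears in \cite{KKK}. There an anti-symplectic involution acts on a path space by composition together with reversal of time, so that it permutes Reeb chords. The equivariant Floer homology given by the Borel construction is then computed from a vanishing theorem and a Leray--Serre spectral sequence.

We use the same kind of action on loops. The Borel construction is taken with respect to the rotation group $\Z_p$, as in the work of Seidel \cite{Sei} and Shelukhin--Zhao \cite{SZ}, and the reversing symmetry $g$ acts on the result. Since no orbit is symmetric, $g$ has trace zero on the contribution of each period. It follows that the Lefschetz number of $g$ on the filtered symplectic homology $SH_*^{<t}$ does not depend on $t$. This alone is no contradiction, because the classes which carry the Lefschetz number may move from one degree to another as $t$ grows.

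\subsection*{Analysis of iterations.}
Suppose that there are finitely many simple orbits. Then $\dim SH_*^{<t}$ is bounded, and the Smith inequality shows that it takes its maximal value on arbitrarily long intervals. The combination of the Smith inequality with uniform vanishing is due to Shelukhin \cite{Sh} for Hamiltonian diffeomorphisms and to \c{C}ineli--Ginzburg--G\"urel \cite{CGG1} for Reeb flows. In \cite{CGG1}, dynamical convexity is then used to show that the maximal value is one.

We leave the maximal value undetermined. Instead we take $p$ large and find an interval, of length proportional to $p$, on which the Leray--Serre spectral sequence degenerates and no $p$-th iterate appears. On this interval the equivariant long exact sequences are short exact, which has two consequences. First, the trace of $g$ is constant \emph{in each degree}, so that some degree is occupied throughout the interval. Secondly, homology can only move to higher degrees, so that no degree stays occupied for long, see Proposition~\ref{prop:increase}. These two statements contradict each other.

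\section{Symplectic homology}\label{sec:SH}

\subsection{Recollection of filtered symplectic homology}
We refer to \cite{Vit2} and \cite[Section~2]{CGG1} for the constructions of this section. Unless stated otherwise, the coefficients lie in the field $\F_p$ with $p$ elements, where $p$ is an odd prime.

\subsubsection{Geometric setup}
Let $(W^{2n},\lambda)$ be a connected Liouville domain with completion $\widehat W=W\cup([1,\infty)\times\p W)$, and put $\alpha=\lambda|_{\p W}$. We assume that $W$ is \emph{graded}, meaning that a trivialization of $\Lambda^n_\C TW$ has been chosen. It determines the Conley--Zehnder index of every periodic orbit, contractible or not. For domains in $\R^{2n}$ we use the standard trivialization.

Periodic Reeb orbits are taken up to time shift, and iterates count as different orbits unless we say \emph{simple}. We write $\Spec$ for the set of their periods. This set is closed under multiplication by positive integers.

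\begin{definition}
A \emph{reversing symmetry} of $W$ is a diffeomorphism $g:W\to W$ with $g^*\lambda=-\lambda$ which takes the chosen trivialization to its complex conjugate up to homotopy. Its Lefschetz number is denoted by $L(g)\in\Z$.
\end{definition}

A diffeomorphism $g$ of $\p W$ with $g^*\alpha=-\alpha$ reverses the Reeb vector field. It therefore sends a periodic Reeb orbit $x$ to the periodic Reeb orbit
$$
(gx)(t):=g(x(-t))
$$
of the same period.

\begin{lemma}\label{lem:fixed}
If $gx$ is a time shift of $x$, then $g$ fixes a point of $x$.
\end{lemma}

\begin{proof}
If $g(x(-t))=x(t+c)$ for all $t$, then $t=-c/2$ gives $g(x(c/2))=x(c/2)$.
\end{proof}

\subsubsection{The filtration by period}\label{sec:filtration}
Let $H:\widehat W\to\R$ vanish on $W$ and be equal to $h(r)$ on $[1,\infty)\times\p W$. We require $h$ to be strictly convex on an interval $(1,r_0)$ and linear of slope $a\notin\Spec$ for $r\geq r_0$. A Reeb orbit of period $T<a$ gives a circle of one-periodic orbits of $H$ on the level $r$ where $h'(r)=T$. Their action is
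$$
a_H(T)=rh'(r)-h(r).
$$
This formula defines an increasing function of $T\in(0,a)$, and
\begin{equation}\label{eq:scaling}
a_{pH}(pT)=p\,a_H(T).
\end{equation}
For $0<s<t<a$ outside $\Spec$ we set
$$
SH_*^{<t}:=HF_*^{(-\infty,a_H(t))}(H),\qquad SH_*^{(s,t)}:=HF_*^{(a_H(s),a_H(t))}(H).
$$
These finite-dimensional spaces are defined by means of a small perturbation of $H$, and they do not depend on $H$. The direct limit of $SH_*^{<t}$ as $t\to\infty$ is the symplectic homology $SH_*(W)$. We use the following standard properties.
\begin{itemize}
\item (Exactness) There is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to SH_j^{<s}\to SH_j^{<t}\to SH_j^{(s,t)}\to SH_{j-1}^{<s}\to\cdots.
\end{equation}
\item (Small periods) If $t<\min\Spec$, then $SH_j^{<t}\cong H_{j+n}(W,\p W)$, compatibly with the cap action of $H^*(W)$.
\item (Locality) If $(s,t)\cap\Spec=\emptyset$, then $SH_*^{(s,t)}=0$. If $(s,t)\cap\Spec=\{T\}$ and there are finitely many orbits of period $T$, then $SH_*^{(s,t)}$ is the direct sum of the local symplectic homologies $SH_*(x)$ of these orbits.
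\end{itemize}

\subsection{Vanishing of symplectic homology}
The following uniform vanishing property is known, see \cite{GS} and \cite[Section~2]{CGG1}. We recall the argument, because we need the constant to be independent of $p$.

\begin{proposition}\label{prop:vanish}
Assume that $SH_*(W;\Z)=0$. Then there is a constant $C>0$, independent of $p$, such that the map $SH_*^{<s}\to SH_*^{<t}$ is zero whenever $t>s+C$.
\end{proposition}

\begin{proof}
The unit is the fundamental class in $H_{2n}(W,\p W;\Z)$. It vanishes in the direct limit, hence in $SH_n^{<C}(W;\Z)$ for some $C$. Reducing the coefficients, we see that it vanishes at the same level over every $\F_p$. The pair-of-pants product maps $SH_*^{<s}\otimes SH_*^{<C}$ to $SH_*^{<t}$, and the product with the unit is the map in question.
\end{proof}

\begin{remark}\label{rem:ball}
The hypothesis holds for domains of restricted contact type in $\R^{2n}$. Such a domain embeds exactly in a ball $B$, we have $SH_*(B;\Z)=0$, and the transfer map $SH_*(B;\Z)\to SH_*(W;\Z)$ preserves units, see \cite{Vit2,Rit}.
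\end{remark}

\section{Equivariant symplectic homology}\label{sec:equiv}

\subsection{$\Z_p$-complexes}
We first isolate the algebra. Let $u$ and $\theta$ be formal variables of degrees $-2$ and $-1$, with $\theta^2=0$. For $i\geq0$ we write $z^i$ for the unique monomial of degree $-i$ in $\F_p[u]\langle\theta\rangle$.

Let $(C_*,\p)$ be a finite-dimensional $\Z$-graded complex over $\F_p$. The Borel construction for a homotopy action of $\Z_p$ on $C_*$ is a complex
$$
C_*^{\Z_p}=C_*\otimes\F_p[u]\langle\theta\rangle
$$
whose differential is $\F_p[u]$-linear and has the form
\begin{equation}\label{eq:diff}
\p^{\Z_p}(x)=\p x+(1-\sigma)x\,\theta+\cdots,\qquad
\p^{\Z_p}(x\theta)=-\p x\,\theta+Nx\,u+\cdots.
\end{equation}
The dots stand for terms which involve higher $z^i$. The chain map $\sigma$ satisfies $\sigma^p=\id$ on $H_*(C)$, and $N$ induces $1+\sigma+\dots+\sigma^{p-1}$. We call $C_*$, together with these data, a \emph{$\Z_p$-complex}. The homology of $C_*^{\Z_p}$ is a finitely generated $\F_p[u]$-module, which we denote by $H_*^{\Z_p}(C)$.

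\subsubsection{Leray--Serre type spectral sequence}
The filtration by the index $i$ is finite in each degree. It gives a spectral sequence of $\F_p[u]$-modules converging to $H_*^{\Z_p}(C)$, with
$$
E^1=H_*(C)\otimes\F_p[u]\langle\theta\rangle,\qquad E^2=H^*(\Z_p;H_*(C)).
$$

\begin{lemma}\label{lem:degenerate}
We have $\rank_{\F_p[u]}H_*^{\Z_p}(C)\leq2\dim H_*(C)$. If equality holds, then $E^1=E^\infty$, the map $\sigma$ is the identity on $H_*(C)$, the module $H_*^{\Z_p}(C)$ is free, and
\begin{equation}\label{eq:dim}
\dim H_j^{\Z_p}(C)=\sum_{i\geq0}\dim H_{j+i}(C)\qquad\text{for all $j$.}
\end{equation}
\end{lemma}

\begin{proof}
The page $E^1$ is free of rank $2\dim H_*(C)$, the rank does not increase from one page to the next, and $E^\infty$ has the same rank as $H_*^{\Z_p}(C)$. This proves the inequality.

Suppose that some differential is non-zero, and take the first one. It acts on a free module, so its image has positive rank, and the rank of the next page is strictly smaller. In the case of equality we therefore have $E^1=E^\infty$. The vanishing of $d^1$ gives $\sigma=\id$, and \eqref{eq:dim} follows by counting dimensions. Finally, $u$ is injective on $E^\infty$, hence on $H_*^{\Z_p}(C)$. A finitely generated graded $\F_p[u]$-module with this property is free.
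\end{proof}

\begin{lemma}\label{lem:gysin}
If $H_j(C)\neq0$, then $H_j^{\Z_p}(C)\neq0$ or $H_{j+1}^{\Z_p}(C)\neq0$.
\end{lemma}

\begin{proof}
Put $Q=C^{\Z_p}/uC^{\Z_p}=C\oplus C\theta$. By \eqref{eq:diff} there is an exact sequence
$$
H_j(Q)\longrightarrow H_j(C)\xrightarrow{\ 1-\sigma\ }H_j(C).
$$
The map $1-\sigma$ is nilpotent on $H_j(C)$, because $(1-\sigma)^p=1-\sigma^p=0$. Its kernel is therefore non-zero, and so is $H_j(Q)$. Multiplication by $u$ gives a second exact sequence
$$
H_j^{\Z_p}(C)\longrightarrow H_j(Q)\longrightarrow H_{j+1}^{\Z_p}(C),
$$
from which the lemma follows.
\end{proof}

\subsection{Definition of equivariant symplectic homology}\label{sec:defequiv}
We only need periods in a bounded range, so we can work with a single Hamiltonian. Choose $H$ as in Section~\ref{sec:filtration}, with a slope $a$ that exceeds all periods under consideration and satisfies $pa\notin\Spec$. Put $K=pH$. The action functional of $K$ is invariant under rotation of loops by $1/p$, and the time-one map of $K$ is the $p$-th iterate of that of $H$.

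Shelukhin and Zhao \cite[Section~6]{SZ} give the Floer complex of $K$ in an action window the structure of a $\Z_p$-complex. They perturb $H$, so that the perturbation of $K$ is $1/p$-periodic in time, and they take a $\Z_p$-equivariant family of almost complex structures parametrized by $S^\infty\subset\C^\infty$. The differential counts pairs $(w,v)$. Here $w$ is a gradient line of the $\Z_p$-invariant Morse function
\begin{equation}\label{eq:morse}
(\zeta_0,\zeta_1,\dots)\longmapsto\sum_k\big(k|\zeta_k|^2+\varepsilon\operatorname{Re}\zeta_k^p\big)
\end{equation}
on $S^\infty$, and $v$ is a Floer cylinder for the almost complex structures along $w$. Our grading is the negative of theirs, up to a shift.

Using the windows $(-\infty,a_K(t))$ and $(a_K(s),a_K(t))$, we obtain $\F_p[u]$-modules
$$
SH_*^{\Z_p,<t}\qquad\text{and}\qquad SH_*^{\Z_p,(s,t)}.
$$
The homology groups of the underlying complexes are $SH_*^{<t}$ and $SH_*^{(s,t)}$. The action filtration gives a long exact sequence of $\F_p[u]$-modules
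\begin{equation}\label{eq:eqles}
\cdots\to SH_j^{\Z_p,<s}\to SH_j^{\Z_p,<t}\to SH_j^{\Z_p,(s,t)}\to SH_{j-1}^{\Z_p,<s}\to\cdots.
\end{equation}

Suppose that $(s,t)\cap\Spec=\{T\}$ and that there are finitely many orbits of period $T$. The corresponding circles of orbits of $K$ have disjoint neighbourhoods, and each circle is invariant under rotation. As the perturbation tends to zero, so does the energy of the cylinders counted in this window. By compactness, each of these cylinders then stays in one of the neighbourhoods, compare \cite[Section~9]{SZ}. Hence
\begin{equation}\label{eq:local}
SH_*^{\Z_p,(s,t)}=\bigoplus_{x\text{ of period }T}SH_*^{\Z_p}(x).
\end{equation}
The summand $SH_*^{\Z_p}(x)$ is computed in the symplectization of an arbitrarily small neighbourhood of $x$.

\subsection{Localization}
The main theorem of \cite{SZ} concerns an exact symplectomorphism $\phi$ of a Liouville manifold and an action window $I$ with generic end points. It states that, after inverting $u$, the $\Z_p$-equivariant Floer homology of $\phi^p$ in the window $pI$ is isomorphic to $HF^I(\phi)\otimes\F_p((u))\langle\theta\rangle$. We apply it to the time-one map of $H$, as is done for the Smith inequality in \cite[Section~2]{CGG1}. In view of \eqref{eq:scaling} it takes the following form.

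\begin{theorem}[Shelukhin--Zhao]\label{thm:localization}
For $0<s<t$ outside $\Spec$ we have
$$
\rank_{\F_p[u]}SH_*^{\Z_p,<t}=2\dim SH_*^{<t/p},\qquad
\rank_{\F_p[u]}SH_*^{\Z_p,(s,t)}=2\dim SH_*^{(s/p,t/p)}.
$$
\end{theorem}

Together with Lemma~\ref{lem:degenerate} this gives the Smith inequality
\begin{equation}\label{eq:smith}
\dim SH_*^{<t/p}\leq\dim SH_*^{<t}\qquad\text{for $t\notin\Spec$.}
\end{equation}

\subsection{The action of a reversing symmetry}\label{sec:action}
Let $g$ be a reversing symmetry. We extend it to $\widehat W$ by $(r,y)\mapsto(r,g(y))$, so that $K\circ g=K$. As in \cite{KKK}, we let it act on loops by
$$
\gamma\longmapsto g\circ\gamma(-\,\cdot\,).
$$
This map preserves the action functional of $K$. It also preserves the Conley--Zehnder index, since $g$ and the reversal of time each change its sign. It turns rotation by $1/p$ into rotation by $-1/p$. Complex conjugation on $S^\infty$ likewise inverts the $\Z_p$-action, and it preserves the function \eqref{eq:morse}.

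It follows that
$$
\big(w,\ v(s,t)\big)\longmapsto\big(\overline w,\ g(v(s,-t))\big)
$$
identifies the moduli spaces for one choice of auxiliary data with those for another choice. In the second choice, an almost complex structure $J_t$ is replaced by $-g_*J_{-t}$, the perturbation is transformed in the same way, and the metric on $S^\infty$ is conjugated. The same map identifies the linearized operators, and hence the orientation lines. Composing with the continuation isomorphism between the two choices, we obtain degree-preserving automorphisms $g_*$ of all the groups in \eqref{eq:les} and \eqref{eq:eqles}. No invariant almost complex structure is required. By construction:
\begin{itemize}
\item (Naturality) The maps $g_*$ commute with the maps in \eqref{eq:les} and in \eqref{eq:eqles}.
\item (Permutation) They send $SH_*(x)$ to $SH_*(gx)$, and $SH_*^{\Z_p}(x)$ to $SH_*^{\Z_p}(gx)$.
\item (Filtration) They preserve the Leray--Serre filtration. The induced map on $E^2$ is the one defined by the inversion of $\Z_p$ and by the non-equivariant map $g_*$.
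\end{itemize}

\begin{remark}\label{rem:localiso}
The local isomorphisms in (Permutation) only use $g$ near the orbit $x$. They are therefore defined for any diffeomorphism of $\p W$ with $g^*\alpha=-\alpha$, and, without reversal of time, for any diffeomorphism with $g^*\alpha=\alpha$. If $\p W$ is simply connected, then the index of an orbit depends only on the contact form, and these isomorphisms preserve the degree.
\end{remark}

In what follows all traces are elements of $\F_p$. We write $\epsilon_i\in\{\pm1\}$ for the scalar by which the inversion acts on $H^i(\Z_p;\F_p)$. Thus $\epsilon_0=1$.

\begin{lemma}\label{lem:trace}
If $\dim SH_*^{<t}=\dim SH_*^{<t/p}$, then for all $j$
$$
\tr\big(g_*\,\big|\,SH_j^{\Z_p,<t}\big)=\sum_{i\geq0}\epsilon_i\tr\big(g_*\,\big|\,SH_{j+i}^{<t}\big).
$$
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:localization} we are in the equality case of Lemma~\ref{lem:degenerate}. Hence $\Z_p$ acts trivially on $SH_*^{<t}$, and the graded pieces of $SH_j^{\Z_p,<t}$ are $H^i(\Z_p;\F_p)\otimes SH_{j+i}^{<t}$. By (Filtration), $g_*$ acts on the $i$-th piece as $\epsilon_i\otimes g_*$.
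\end{proof}

\begin{lemma}\label{lem:lefschetz}
Assume that there are finitely many simple Reeb orbits, that $g$ has no fixed point on $\p W$, and that $p$ does not divide $L(g)$. Then
$$
\sum_j(-1)^j\tr\big(g_*\,\big|\,SH_j^{<t}\big)\neq0\qquad\text{for all $t\notin\Spec$.}
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:fixed}, $g$ sends no periodic orbit to itself. If $(s,t)$ contains a single period, then $g_*$ permutes the summands of $SH_j^{(s,t)}$ without preserving any of them, and so it has trace zero. By \eqref{eq:les} the alternating sum is independent of $t$, and we may take $t<\min\Spec$.

The space $SH_*^{<t}=H_{*+n}(W,\p W)$ is then a free $H^*(W)$-module of rank one, generated by the fundamental class. The cap action is defined by evaluating Floer cylinders at the point $(0,0)$, which is fixed by the reversal of time. Hence $g_*$ intertwines the cap action in the same way as the map induced by $g$ in singular homology. Both maps multiply the fundamental class by a non-zero scalar, so they are proportional. The alternating sum is thus a non-zero multiple of the Lefschetz number of $g$ on the pair $(W,\p W)$, reduced modulo $p$. Since $g|_{\p W}$ has no fixed point, this Lefschetz number equals $L(g)$.
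\end{proof}

\section{On the number of periodic Reeb orbits}\label{sec:number}

In Sections~\ref{sec:iterations}--\ref{sec:increase} we assume that $W$ is a connected graded Liouville domain with $SH_*(W;\Z)=0$ and with finitely many simple Reeb orbits. No symmetry is involved in these sections. We denote the simple orbits by $x_1,\dots,x_r$ and their periods by $T_1,\dots,T_r$, and we put $\nu=\sum_i1/T_i$. The number of periodic orbits whose period lies in a given interval of length $\ell$ is at most
\begin{equation}\label{eq:count}
\nu\ell+r.
\end{equation}

\subsection{Local homology and iterations}\label{sec:iterations}
Let $\psi$ be the germ of the return map of a simple orbit $x$. By our finiteness assumption, its fixed point is isolated for every iterate $\psi^k$. We use two known facts about local Floer homology, which are valid over any field. They are the Floer-theoretic form of the estimates of Gromoll and Meyer \cite{GM}.
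\begin{itemize}
\item (\cite{McL,Fen}, see also \cite[Section~2]{CGG1}) We have $\dim SH_*(x^k)\leq2\dim HF_*^{\mathrm{loc}}(\psi^k)$.
\item (\cite[Theorem~1.1]{GG}) If no eigenvalue of $D\psi$ other than $1$ is a $k$-th root of unity, then $HF_*^{\mathrm{loc}}(\psi^k)$ and $HF_*^{\mathrm{loc}}(\psi)$ are isomorphic up to a shift of degree.
\end{itemize}

\begin{lemma}\label{lem:bounded}
There is an integer $m_0$, independent of $p$, such that $\dim SH_*^{<t}\leq m_0$ for all $t\notin\Spec$.
\end{lemma}

\begin{proof}
We first bound the local homology. Let $q$ be the least common multiple of the orders of those eigenvalues of $D\psi$ which are roots of unity, with $q=1$ if there are none. Given $k$, put $d=\gcd(k,q)$. An eigenvalue $\mu$ of $D\psi$ with $\mu^k=1$ satisfies $\mu^d=1$. The second fact therefore applies to the $(k/d)$-th iterate of $\psi^d$, and
$$
\dim SH_*(x^k)\leq2\dim HF_*^{\mathrm{loc}}(\psi^d).
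$$
Fix a small non-degenerate perturbation of $\psi^d$ for each divisor $d$ of $q$. The number of its fixed points bounds $\dim HF_*^{\mathrm{loc}}(\psi^d)$ over every field. Since there are finitely many simple orbits, we obtain a constant $B$ with $\dim SH_*(x_i^k)\leq B$ for all $i$, $k$ and $p$.

Now choose $t'\notin\Spec$ with $t+C<t'<t+C+1$, where $C$ is the constant of Proposition~\ref{prop:vanish}. By that proposition and \eqref{eq:les}, the map $SH_{*+1}^{(t,t')}\to SH_*^{<t}$ is onto. Locality and \eqref{eq:count} give
$$
\dim SH_*^{<t}\leq\dim SH_*^{(t,t')}\leq B\big(\nu(C+1)+r\big).\qedhere
$$
\end{proof}

\subsection{A long interval without $p$-th iterates}
Put $\delta=1/(\nu+r+1)$. This number does not depend on $p$.

\begin{proposition}\label{prop:interval}
For every odd prime $p$ there is an open interval $I\subset(0,\infty)$ of length $\delta p$ such that
\begin{enumerate}
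\item $t/p\notin\Spec$ for all $t\in I$;
\item $\dim SH_*^{<t}=\dim SH_*^{<t/p}$ for all $t\in I\setminus\Spec$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bounded}, the function $t\mapsto\dim SH_*^{<t}$ attains a maximal value $m$. It is locally constant outside the discrete set $\Spec$, so it equals $m$ on an open interval $I_0$. By \eqref{eq:smith} and induction, it equals $m$ on $p^kI_0\setminus\Spec$ for every $k\geq0$.

Choose $k$ so that $p^kI_0$ contains an open interval of length one. By \eqref{eq:count}, this interval contains at most $\nu+r$ points of $\Spec$. It therefore contains an open interval $I_1$ of length $\delta$ which is disjoint from $\Spec$. The interval $I=pI_1\subset p^{k+1}I_0$ has both properties.
\end{proof}

We fix such an interval $I$, and we choose the slope in Section~\ref{sec:defequiv} larger than $\sup I$.

\begin{corollary}\label{cor:short}
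For $s<t$ in $I\setminus\Spec$ and for all $j$, the sequence
$$
0\longrightarrow SH_j^{\Z_p,<s}\longrightarrow SH_j^{\Z_p,<t}\longrightarrow SH_j^{\Z_p,(s,t)}\longrightarrow0
$$
is exact.
\end{corollary}

\begin{proof}
By property (1) we have $SH_*^{(s/p,t/p)}=0$, so $SH_*^{\Z_p,(s,t)}$ is a torsion module by Theorem~\ref{thm:localization}. By property (2), the same theorem and Lemma~\ref{lem:degenerate}, the module $SH_*^{\Z_p,<s}$ is free. The connecting map in \eqref{eq:eqles} is $\F_p[u]$-linear, and hence it vanishes.
\end{proof}

\subsection{Degree increasing property}\label{sec:increase}
For $t\in I\setminus\Spec$ we abbreviate
$$
n_j(t):=\sum_{i\geq j}\dim SH_i^{<t}.
$$
By \eqref{eq:dim} this is the dimension of $SH_j^{\Z_p,<t}$. Corollary~\ref{cor:short} therefore gives
\begin{equation}\label{eq:monotone}
n_j(t)-n_j(s)=\dim SH_j^{\Z_p,(s,t)}\geq0\qquad\text{for $s<t$ in $I\setminus\Spec$.}
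\end{equation}
In other words, along $I$ the homology only moves to higher degrees. The next statement takes the place of an index condition.

\begin{proposition}\label{prop:increase}
Assume that
\begin{equation}\label{eq:large}
\delta p>(2m_0+1)(C+1).
\end{equation}
Then for every $d\in\Z$ there is $t\in I\setminus\Spec$ with $SH_d^{<t}=0$.
\end{proposition}

\begin{proof}
Suppose that $SH_d^{<t}\neq0$ for all $t\in I\setminus\Spec$. By \eqref{eq:large} we can choose points
$$
t_0<t_1<\dots<t_{2m_0+1}
$$
in $I\setminus\Spec$ with $t_{k+1}>t_k+C$. The map $SH_d^{<t_k}\to SH_d^{<t_{k+1}}$ is zero by Proposition~\ref{prop:vanish}, so \eqref{eq:les} shows that $SH_{d+1}^{(t_k,t_{k+1})}\neq0$. By Lemma~\ref{lem:gysin}, the module $SH_*^{\Z_p,(t_k,t_{k+1})}$ is non-zero in degree $d+1$ or in degree $d+2$.

It follows from \eqref{eq:monotone} that $n_{d+1}+n_{d+2}$ increases by at least one from $t_k$ to $t_{k+1}$. Its total increase is thus at least $2m_0+1$. But this function takes values in $[0,2m_0]$ by Lemma~\ref{lem:bounded}, which is a contradiction.
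\end{proof}

Since $\delta$, $m_0$ and $C$ are independent of $p$, condition \eqref{eq:large} holds for all sufficiently large primes.

\subsection{Reversing symmetries without fixed points}
We can now prove the general form of our first result.

\begin{theorem}\label{thm:main}
Let $(W,\lambda)$ be a connected graded Liouville domain with $SH_*(W;\Z)=0$. Assume that $W$ has a reversing symmetry $g$ with $L(g)\neq0$ which has no fixed point on $\p W$. Then $\p W$ carries infinitely many simple periodic Reeb orbits.
\end{theorem}

\begin{proof}
Suppose that there are finitely many. Choose an odd prime $p>|L(g)|$ satisfying \eqref{eq:large}, and let $I$ be the interval of Proposition~\ref{prop:interval}. For $t\in I\setminus\Spec$ put
$$
\tau_j(t):=\tr\big(g_*\,\big|\,SH_j^{<t}\big)\in\F_p.
$$

\medskip
\noindent\textbf{Claim.} \emph{For each $j$ the function $\tau_j$ is constant.}

It suffices to compare two points $s<t$ of $I\setminus\Spec$ with exactly one period between them. By Lemma~\ref{lem:fixed}, the map $g_*$ permutes the summands in \eqref{eq:local} without preserving any of them. Its trace on $SH_j^{\Z_p,(s,t)}$ is therefore zero for every $j$. By Corollary~\ref{cor:short}, its traces on $SH_j^{\Z_p,<s}$ and on $SH_j^{\Z_p,<t}$ agree. Lemma~\ref{lem:trace} turns this into
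$$
\sum_{i\geq0}\epsilon_i\big(\tau_{j+i}(t)-\tau_{j+i}(s)\big)=0\qquad\text{for all $j$.}
$$
All terms vanish in large degrees, and $\epsilon_0=1$. Descending induction on $j$ gives $\tau_j(s)=\tau_j(t)$, which proves the claim.

\medskip
By Lemma~\ref{lem:lefschetz}, one of the constants $\tau_d$ is non-zero. For this $d$ we have $SH_d^{<t}\neq0$ for all $t\in I\setminus\Spec$, contrary to Proposition~\ref{prop:increase}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Since $g$ preserves the bounded neighbourhood $W$ of the origin, the closure $G$ of the group generated by $g$ is compact, and it preserves $W$. Each $f\in G$ satisfies $f^*\omega=\chi(f)\omega$, where $\chi:G\to\{\pm1\}$ is a continuous character with $\chi(g)=-1$. Let $\lambda_1$ be a primitive of $\omega$ on $\R^{2n}$ whose Liouville vector field $X$ points outwards along $\p W$. Using the Haar probability measure, we put
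$$
\lambda:=\int_G\chi(f)\,f^*\lambda_1\,df.
$$
Then $d\lambda=\omega$ and $g^*\lambda=-\lambda$. The Liouville vector field of $\lambda$ is the average of the vector fields $f^*X$, so it points outwards as well.

Being linear, $g$ is compatible with the standard grading, and hence it is a reversing symmetry of $(W,\lambda)$. Its only fixed point is the origin, and the Lefschetz--Hopf formula gives
$$
L(g)=\operatorname{sign}\det(\id-g)=\pm1.
$$
By Remark~\ref{rem:ball} we have $SH_*(W;\Z)=0$, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mech}]
Let $W$ be the component of $\{E\leq c\}$ which contains the origin. It is invariant under the map \eqref{eq:g}, which fixes no non-zero vector. For $\varepsilon>0$ consider the vector field
$$
X=p\cdot\p_p+\varepsilon\big(\nabla U(q)\cdot\p_q-(\Hess U(q)\,p)\cdot\p_p\big).
$$
Its first term is a Liouville vector field and its second term is Hamiltonian. Hence $X$ is a Liouville vector field on $\R^{2n}$. We have
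$$
dE(X)=|p|^2-\varepsilon\langle\Hess U(q)\,p,p\rangle+\varepsilon|\nabla U(q)|^2.
$$
For small $\varepsilon$ this is at least $\frac12|p|^2+\varepsilon|\nabla U(q)|^2$ on $\p W$, which is positive because $c$ is a regular value. So $W$ is of restricted contact type, and the assertion follows from Theorem~\ref{thm:linear}.
\end{proof}

For Theorem~\ref{thm:real} the symmetry is only given on the boundary. We therefore replace traces by dimensions modulo two.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Suppose that $\alpha$ has finitely many simple orbits. The covering $S^{2n-1}\to Y$ is finite, so the same holds for the lifted form $\widetilde\alpha$. We identify $(S^{2n-1},\widetilde\alpha)$ with the boundary of a starshaped domain $W\subset\R^{2n}$. Let $G$ be the finite group consisting of the deck transformations and the lifts of $\rho$. The deck transformations preserve $\widetilde\alpha$ and form a subgroup $G_0$ of index two. The remaining elements send $\widetilde\alpha$ to $-\widetilde\alpha$.

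The group $G$ acts on the set of periodic Reeb orbits of each period. If an element of $G\setminus G_0$ sent an orbit to itself, then it would have a fixed point by Lemma~\ref{lem:fixed}, and so would $\rho$. All stabilizers are thus contained in $G_0$, and every $G$-orbit has an even number of elements. By Remark~\ref{rem:localiso}, Reeb orbits in the same $G$-orbit have isomorphic graded local homologies, both equivariant and non-equivariant. Consequently, if $(s,t)$ contains a single period, then
\begin{equation}\label{eq:even}
\dim SH_j^{(s,t)}\equiv\dim SH_j^{\Z_p,(s,t)}\equiv0\pmod2\qquad\text{for all $j$.}
\end{equation}

Choose an odd prime $p$ satisfying \eqref{eq:large}, and let $I$ be as before. For small $t$ the space $SH_*^{<t}$ is one-dimensional. By \eqref{eq:les} and \eqref{eq:even}, its dimension is odd for all $t\notin\Spec$. By \eqref{eq:monotone} and \eqref{eq:even}, the parity of each $n_j(t)$ is constant on $I\setminus\Spec$. The same is then true of
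$$
\dim SH_j^{<t}=n_j(t)-n_{j+1}(t).
$$
Hence there is a degree $d$ such that $\dim SH_d^{<t}$ is odd for all $t\in I\setminus\Spec$. This contradicts Proposition~\ref{prop:increase}.
\end{proof}

\begin{remark}
The argument gives no lower bound for the growth of the number of simple orbits, because we have no control on the position of the interval $I$. It also does not decide the case of a linear reversing symmetry which has non-zero fixed vectors but is not an involution.
\end{remark}

\end{document}
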